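\documentclass{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Optimal Complexity of Quasi-Newton Methods\\ for Stationary Points and Saddle Point Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many gradients are needed to find an $\eps$-stationary point of a function on $\R^n$ whose gradient and (possibly indefinite) Hessian are Lipschitz continuous. In every dimension $n\ge C\log^2(1/\eps)$, the answer is $\Theta(\min\{n^{1/3}\eps^{-3/2},\eps^{-7/4}\})$. Our main contribution is the lower bound. It holds for all randomized algorithms that use function values, gradients and Hessian-vector products, so it limits every quasi-Newton method built from this information. We also determine the complexity, up to absolute constants, when any prescribed number of exact Hessians is available. For nonconvex-strongly-concave saddle point problems, we obtain the optimal dependence on dimension and accuracy up to one logarithmic factor.
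\end{abstract}

\section{Introduction}

We consider the problem of finding a point $x\in\R^n$ such that
\begin{equation}\label{eq:goal}
\|\nabla f(x)\|\le\eps,
\end{equation}
where $f$ is smooth and bounded below, and its Hessian may be indefinite. This is the basic task of nonconvex optimization. Saddle point problems that are strongly concave in the maximization variable also reduce to it.

Cubic regularized Newton solves \eqref{eq:goal} in $\OO(\eps^{-3/2})$ iterations \cite{NP}, which is optimal \cite{CDHS1}, but it evaluates a Hessian at every step. Methods that use only gradients need $\OO(\eps^{-7/4})$ queries \cite{CDHS0,LL}. For deterministic gradient methods in unrestricted dimension, Carmon et al.\ \cite{CDHS2} proved the lower bound $\Omega(\eps^{-12/7})$, and Zhou \cite{Zhou} recently raised it to $\Omega(\eps^{-7/4})$.

Quasi-Newton methods aim at the speed of Newton's method without its Hessians. They do so by carrying curvature information from one iterate to the next. Their explicit rates were first local, for convex problems \cite{RN} and then for the indefinite Hessians of saddle point problems \cite{LiuLuo}. Global rates for \eqref{eq:goal} came later. Reusing a finite-difference Hessian gives $\OO(n^{1/2}\eps^{-3/2})$ gradients \cite{DCJ,DG}, and learning the Hessian online gives $\OO(n^{1/4}\eps^{-13/8})$ \cite{JMP}. Adil et al.\ \cite{ABSZ} reached $\tilde\OO(n^{1/3}\eps^{-3/2})$. Mokhtari and Patitucci \cite{MP} gave a quasi-Newton method that improves on $\eps^{-7/4}$ when $n<\eps^{-3/4}$.

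These results leave open how much the reuse of curvature can save. The lower bounds beyond $\eps^{-3/2}$ cited above do not settle this. They spend a fresh dimension on each query, whereas quasi-Newton methods gain when the number of queries is far larger than $n$. They also do not cover randomized updates such as those of \cite{LiuLuo}.

In this paper we answer the question for all $n\ge C\log^2(1/\eps)$. Table~\ref{tab} gives a comparison, and Theorem~\ref{thm:main} gives the dependence on all parameters.
\begin{itemize}
\item Every algorithm without Hessians, randomized or not, needs $\Omega(\min\{n^{1/3}\eps^{-3/2},\eps^{-7/4}\})$ queries. Hence the exponent $1/3$ and the threshold $n\approx\eps^{-3/4}$ are both sharp.
\item With $h$ exact Hessians, $1\le h\le\eps^{-3/2}$, the lower bound becomes $\Omega(\min\{n^{1/3}\eps^{-3/2},\eps^{-7/4},h^{-1/2}\eps^{-9/4}\})$.
\item A deterministic method attains these bounds. Such upper bounds were known up to logarithmic factors \cite{ABSZ}. We include a short proof without these factors.
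\end{itemize}

\begin{table}[t]
\centering\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}\hline
Reference & Queries & Algorithms & Dimension\\\hline
\cite{LL} & $\OO(\eps^{-7/4})$ & & any\\
\cite{JMP} & $\OO(n^{1/4}\eps^{-13/8})$ & & any\\
\cite{ABSZ} & $\tilde\OO(n^{1/3}\eps^{-3/2}+n)$ & & any\\\hline
\cite{CDHS1} & $\Omega(\eps^{-3/2})$ & randomized & sufficiently large\\
\cite{CDHS2} & $\Omega(\eps^{-12/7})$ & deterministic & sufficiently large\\
\cite{Zhou} & $\Omega(\eps^{-7/4})$ & deterministic & sufficiently large\\\hline
Theorem~\ref{thm:main} & $\Theta(\min\{n^{1/3}\eps^{-3/2},\eps^{-7/4}\})$ & both & $n\ge C\log^2(1/\eps)$\\\hline
\end{tabular}
\caption{Query complexity of \eqref{eq:goal} without Hessian queries, for fixed smoothness constants and initial gap.}\label{tab}
\end{table}

\paragraph{Paper Organization}
Section~\ref{sec:pre} fixes the problem class and the oracle model. Section~\ref{sec:main} states the main theorem, gives the algorithm, and builds the lower bound, first for quadratic problems and then in general. Section~\ref{sec:ext} treats saddle point problems, and Section~\ref{sec:con} concludes. The appendix contains every proof.

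\section{Notation and Preliminaries}\label{sec:pre}

We write $\|\cdot\|$ for the Euclidean norm and for the induced norms of matrices and multilinear forms. We set $\br{w}=\sqrt{1+\|w\|^2}$, and $P_V$ is the orthogonal projector onto a subspace $V$. Unless stated otherwise, the constants in $\OO$, $\Omega$ and $\Theta$ below are absolute.

\begin{assumption}\label{as:smooth}
The function $f:\R^n\to\R$ is twice differentiable, $\nabla f$ is $L$-Lipschitz, and $\nabla^2f$ is $L_2$-Lipschitz.
\end{assumption}

\begin{assumption}\label{as:gap}
We have $f(0)-\inf f\le\Delta$.
\end{assumption}

The problem has two scale-invariant parameters,
\[
N=\frac{\Delta\sqrt{L_2}}{\eps^{3/2}}\qquad\text{and}\qquad\kappa=\frac{L}{\sqrt{L_2\eps}}.
\]
The first is the order of the iteration count of cubic regularized Newton. The second plays the role of a condition number.

\begin{definition}
A \emph{cheap query} $(x,v)$ returns $f(x)$, $\nabla f(x)$ and $\nabla^2f(x)v$. A \emph{Hessian query} $x$ returns $f(x)$, $\nabla f(x)$ and $\nabla^2f(x)$. For an integer $h\ge0$, let $T_h$ be the least $T$ for which some randomized algorithm makes at most $T$ queries, at most $h$ of them Hessian queries, and solves \eqref{eq:goal} with probability at least $1/2$ for every $f$ satisfying Assumptions~\ref{as:smooth} and~\ref{as:gap}.
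\end{definition}

The algorithm knows all parameters, and its memory and computation are unrestricted. Secant methods with line searches and the random Broyden family methods of \cite{LiuLuo} use only cheap queries. Greedy updates that read a whole matrix diagonal are counted as Hessian queries.

Both of our bounds use the Fej\'er polynomial $p_j$ of degree $j-1$, defined by $p_j(\sin^2\theta)=\sin^2(j\theta)/(j\sin\theta)^2$. It satisfies
\begin{equation}\label{eq:fejer}
p_j(0)=1,\qquad 0\le p_j(\lambda)\le\min\{1,1/(j^2\lambda)\}\quad\text{for }0<\lambda\le1.
\end{equation}

\section{Optimal Complexity for Finding Stationary Points}\label{sec:main}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $N\ge C$, $\kappa\ge C$, $n\ge C\log^2N$ and $h\ge0$,
\[
T_h=\Theta(Nm_*),\qquad m_*=\min\Big\{\sqrt\kappa,\ \ n^{1/3}+\frac nN,\ \ 1+\sqrt{\frac Nh}\Big\},
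\]
where the last entry is omitted if $h=0$. The upper bound is attained by a deterministic method whose cheap queries use only gradients.
\end{theorem}

Thus $m_*$ is the best possible number of queries per Newton step.

\subsection{A Quasi-Newton Method}\label{sec:upper}

After rescaling $x$ and $f$, we may take $L_2=1$ and $\eps=21$. Then $\Delta=\OO(N)$ and $L=\OO(\kappa)$. Algorithm~\ref{alg} keeps a symmetric estimate $B$ within distance $K$ of the current Hessian and uses it as a preconditioner, following the idea of \cite{DCJ,ABSZ}. As in \cite{LiuLuo}, indefiniteness is handled by squaring. Given an integer $K\ge1$, put
\[
j=\lceil\sqrt{3K}\rceil,\qquad p(\lambda)=p_j(\lambda/j^2),\qquad \psi_1(\lambda)=\frac{1-p(\lambda)}\lambda,\qquad\psi_2(\lambda)=\frac{1-p(\lambda)^2}\lambda.
\]

\begin{algorithm}[t]
\caption{Preconditioned Quasi-Newton Method}\label{alg}
\begin{algorithmic}[1]
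\STATE \textbf{Input:} $x_0=0$ and one of the following options, where $N'=\lfloor4\Delta\rfloor+1$.\\
\quad Option I: $K=\lceil L\rceil$, and $B=0$ throughout.\\
\quad Option II: $K=\lceil n^{2/3}\rceil$, and $B$ is refreshed by $n$ gradient differences.\\
\quad Option III: $K=\lceil N'/h\rceil$, and $B$ is refreshed by a Hessian query.
\FOR{$i=0,1,\dots$}
\STATE If $K$ divides $i$, refresh $B$ at $x_i$ and set $S=(I+B^2/K^2)^{-1/4}$.
\STATE Let $\tilde g=S\nabla f(x_i)$ and $\tilde H=S\nabla^2f(x_i)S$. Products with $\tilde H$ are formed by gradient differences.
\STATE $s_1=-\psi_1(\tilde H)\tilde g$,\quad $s_2=-\psi_2(\tilde H)\tilde g$,\quad $r=S^{-1}p(\tilde H)\tilde g$.
\STATE If $\|s_2\|<1$, \textbf{return} $x_i+Ss_1-(B^2+K^2I)^{-1}Br$.
\STATE $x_{i+1}=x_i+Ss_2/\|s_2\|$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:upper}
Let $N,\kappa\ge1$. Algorithm~\ref{alg} solves \eqref{eq:goal} within $N'$ iterations. Options I, II and III use $\OO(N\sqrt\kappa)$, $\OO(Nn^{1/3}+n)$ and $\OO(N+N\sqrt{N/h})$ queries respectively. Option III makes at most $h$ Hessian queries, and the other two make none.
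\end{theorem}

\subsection{Lower Bounds for Quadratic Problems}\label{sec:quad}

We first show that $J$ linear problems with a common matrix can cost $\Omega(m)$ products each, in dimension only $\OO(mJ)$. Let $m$ be a positive multiple of $1000$ and let $J\ge1$. Put $k=C_1J$ and $d=mk$, where $C_1\ge10^6$ is a sufficiently large absolute integer. Draw $M\in\R^{(d-k)\times d}$ and $\xi_1,\dots,\xi_J\in\R^d$ with independent standard Gaussian entries. Define
\[
W=\frac{M^\top M}{9d},\qquad P=P_{\ker M},\qquad
b_t=\frac{p_{m/1000}(W)\xi_t}{\sqrt k},\qquad
v_t=\frac{p_{400m}(W)\xi_t}{\sqrt k},\qquad
\bar v_t=\frac{P\xi_t}{\sqrt k}.
\]
The \emph{hint} $b_t$ has null component $Pb_t=\bar v_t$, and the \emph{answer} $v_t$ approximates this component.

\begin{lemma}\label{lem:good}
With probability at least $0.9$, we have $\|W\|\le1$, every nonzero eigenvalue of $W$ is at least $(20m)^{-2}$, and
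\[
0.9\le\|\bar v_t\|\le1.1,\qquad\|v_t-\bar v_t\|\le0.01,\qquad\|b_t\|\le400\qquad(1\le t\le J).
\]
\end{lemma}

\begin{definition}\label{def:game}
A \emph{puzzle} consists of the above data conditioned on the event of Lemma~\ref{lem:good}. It is played in $J$ rounds. At the start of round $t$, the player receives $b_t$. In a \emph{move}, the player submits $z,z'\in\R^d$ and receives $Wz$ and $Wz'$. If $v_t^\top z>\|z\|/2$, the player also receives $v_t$ and the round ends.
\end{definition}

The key fact is that no new direction has much overlap with the kernel, whatever has been learned before.

\begin{lemma}\label{lem:overlap}
Let $M$ be unconditioned. Suppose an algorithm with coins independent of $M$ multiplies $W$ by adaptively chosen orthonormal vectors $e_1,e_2,\dots$. There is a filtration $(\mathcal F_i)$, with the coins and the first $i$ products measurable in $\mathcal F_i$, such that
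\[
\E\big[\|Pe_{i+1}\|^2\mid\mathcal F_i\big]\le2/m\qquad\text{for all }i\le d/2.
\]
\end{lemma}

Hints and answers are polynomials in $W$ applied to independent vectors. Revealing them can therefore be simulated by further products, and Lemma~\ref{lem:overlap} still applies.

\begin{theorem}\label{thm:puzzle}
Any randomized player finishes a puzzle within $Jm/2000$ moves with probability at most $0.1$.
\end{theorem}

\subsection{Lower Bounds for General Problems}\label{sec:gen}

We now force an algorithm to play many independent puzzles in the same space $\R^d$. A puzzle enters the objective through a quadratic form of norm about $m^2$. As the Hessian is Lipschitz, replacing this form by another takes a distance of about $m^2$, and so uses about $m^2$ of the initial gap. With $J\approx m^2$ rounds per puzzle, this cost is constant per round. The dimension is then $d\approx m^3$, which explains the exponent $1/3$.

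\subsubsection{Construction}

Let $J=2^{\tau_0}$ and $\tau\ge\tau_0$, and assume that
\begin{equation}\label{eq:cond}
\tau=\tau_0\qquad\text{or}\qquad J\ge m^2/2.
\end{equation}
The rounds are scheduled by a smooth binary counter. Take the complete binary tree of height $\tau$, with leaves $t=1,\dots,2^\tau$ numbered from left to right at height $0$. A node $\nu$ has left child $\nu0$ and right child $\nu1$. Let $\nu(t)$ be the lowest common ancestor of the leaves $t$ and $t+1$. Each internal node equals $\nu(t)$ for exactly one $t<2^\tau$.

The nodes of height $\tau_0$ are called \emph{epochs}. Each epoch $E$ gets a puzzle with matrix $W_E$, whose pairs $(b_t,v_t)$ are assigned in order to the $J$ leaves below $E$. Each internal node $\nu$ gets a \emph{key} $u_\nu$, uniform on the unit sphere of $\R^{n_0}$, where $n_0=\lceil8\ln(10m4^\tau)\rceil$. All puzzles and keys are independent. The variable is
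\[
x=(w_1,\dots,w_\tau,z)\in(\R^{n_0})^\tau\times\R^d,
\]
and all nodes of height $\ell\ge1$ share the block $w_\ell$.

Fix a $C^\infty$ function $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$ and $0\le\chi'\le2$. Put
\[
\Lambda_a(q)=\int_{-\infty}^q\chi(s)\chi(a+1-s)\,ds,\qquad\gamma(q)=4\Lambda_3(q+2).
\]
The ramp $\Lambda_a$ vanishes for $q\le0$, takes values in $[0,a+1]$, and has slope in $[0,1]$, equal to $1$ on $[1,a]$. Hence $0\le\gamma\le16$, and $\gamma'=4$ on $[-1,1]$. We use the constants $R=10^4$, $Z=500R$ and $a=400RZ$, and set $K=10^8m^2$ and
\[
r_\ell=\begin{cases}2^{3\ell/4},&\ell\le\tau_0,\\ 2^{3\ell/4}+100KZ^22^{3(\ell-\tau_0)/4},&\ell>\tau_0,\end{cases}
\qquad D_0=2a+2,\qquad D_\ell=2D_{\ell-1}+16r_\ell+20.
\]

Each node has a \emph{gain} $G_\nu$ and a \emph{completion signal} $\phi_\nu\in[0,1]$. At a leaf,
\[
G_t=\Lambda_{2a+1}(a+1+R\,b_t^\top z),\qquad\phi_t=\chi\big(v_t^\top z-\br z/2\big).
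\]
At a node $\nu$ of height $\ell\ge1$, let
\[
q_\nu=u_\nu^\top w_\ell-\br{w_\ell}/2,\qquad\alpha_\nu=\chi(q_\nu/r_\ell-1),\qquad\beta_\nu=\chi(q_\nu/r_\ell-3),
\]
and define $\phi_\nu=\beta_\nu\phi_{\nu1}$ and
\begin{equation}\label{eq:rec}
G_\nu=(1-\alpha_\nu)\big[G_{\nu0}+\phi_{\nu0}\gamma(q_\nu)\big]+\alpha_\nu(D_{\ell-1}+16)+\beta_\nu G_{\nu1}+4\Lambda_{4r_\ell}(q_\nu).
\end{equation}
When the left child is complete, the term $\gamma$ reveals the key and starts to increase $q_\nu$. The ramp continues this motion. Along the way, the left gain is replaced by a constant upper bound, which frees its coordinates for the right child.

Finally, define weights by $\omega_{\rm root}=1$, $\omega_{\nu0}=\omega_\nu(1-\alpha_\nu)$ and $\omega_{\nu1}=\omega_\nu\beta_\nu$. Let $\zeta(s)=\int_0^s\chi(2-s')\,ds'$ and $\rho(z)=K\zeta(\|z\|/K)\,z/\|z\|$, so that $\rho$ is bounded and $\rho(z)=z$ for $\|z\|\le K$. The hard function is
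\begin{equation}\label{eq:F}
F(x)=\sum_{\ell=1}^\tau\br{w_\ell}+\frac12\|z\|^2+\sum_E\omega_EQ_E(z)-G_{\rm root},\qquad Q_E(z)=\frac K2\rho(z)^\top W_E\,\rho(z).
\end{equation}

\subsubsection{Complexity Analysis}

The next two lemmas hold for every realization of the puzzles and keys. The first shows that the smoothness constants do not grow with the height of the tree.

\begin{lemma}\label{lem:smooth}
There is an absolute constant $C_2$ such that $F(0)-\inf F\le C_22^\tau$, and $\|\nabla^2F\|\le C_2m^2$ and $\|\nabla^3F\|\le C_2$ everywhere.
\end{lemma}

The second shows that approximate stationary points occur only where the counter has finished.

\begin{lemma}\label{lem:stat}
If $\|\nabla F(x)\|\le0.1$, then $\omega_t(x)\phi_t(x)=1$ for the last leaf $t=2^\tau$.
\end{lemma}

The keys prevent an algorithm from skipping a round. Together with Theorem~\ref{thm:puzzle}, this gives the following bound.

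\begin{theorem}\label{thm:lower}
Suppose a randomized algorithm makes at most $T$ queries to $F$, at most $h$ of them Hessian queries. It outputs a point with $\|\nabla F\|\le0.1$ with probability at most $0.3$ in each of the following cases:
\begin{enumerate}
\item $T+1<2^\tau$;
\item $T+1\le m2^\tau/8000$ and $h\le2^{\tau-\tau_0}/4$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} follows by taking $2^\tau$ proportional to $N$ and $m$ proportional to $m_*$, and rescaling $F$.

\section{Extension for Saddle Point Problems}\label{sec:ext}

We now consider $\min_{x\in\R^{n_x}}\max_{y\in\R^{n_y}}f(x,y)$. For convex-concave problems, such as those of \cite{LiuLuo}, cutting plane methods already need only $n_x+n_y$ gradients up to logarithmic factors \cite{JLSW}. We therefore drop convexity in $x$.

\begin{assumption}\label{as:saddle}
The function $f(x,y)$ satisfies Assumption~\ref{as:smooth} and is $\mu$-strongly concave in $y$, where $0<\mu\le L$. The function $\Phi(x)=\max_yf(x,y)$ satisfies Assumption~\ref{as:gap}, and the maximizer of $f(0,\cdot)$ has norm at most $D$.
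\end{assumption}

\begin{corollary}\label{cor:saddle}
Fix $L,L_2,\mu,\Delta$ and $D$, and let constants depend on them. Let $\eps$ be sufficiently small and $n_x\ge C\log^2(1/\eps)$. Put $T_*=\min\{n_x^{1/3}\eps^{-3/2},\eps^{-7/4}\}$. Under Assumption~\ref{as:saddle}, finding $(x,y)$ with $\|\nabla f(x,y)\|\le\eps$ with probability at least $1/2$ requires $\Omega(T_*)$ cheap queries. A deterministic method finds such a point with $\OO(T_*\log(1/\eps))$ gradients.
\end{corollary}

\paragraph{Related Work}
Our construction uses several earlier ideas. Chains with monotone terms, hidden random directions and radial truncation come from Carmon et al.\ \cite{CDHS1}. Placing an ill-conditioned quadratic problem between consecutive links is the approach of \cite{CDHS2,Zhou}. The conditioning argument behind Lemma~\ref{lem:overlap} is that of Braverman et al.\ \cite{BHSW}, and overlaps with hidden eigenvectors were tracked by Simchowitz et al.\ \cite{SER}. Long hidden paths in low dimension go back to \cite{HPV,Vav}. What we add is the lower bound for many rounds with one matrix (Theorem~\ref{thm:puzzle}), and the counter \eqref{eq:rec}, which reuses coordinates at only a constant-factor cost in smoothness and initial gap.

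\section{Conclusion}\label{sec:con}

We have determined the query complexity of finding stationary points as a function of the accuracy, the smoothness constants, the dimension and the number of Hessians. For $n$ between $C\log^2(1/\eps)$ and $\eps^{-3/4}$, one Newton step is worth $\Theta(n^{1/3})$ gradients, and neither randomization nor Hessian-vector products lower this price. Our results do not cover smaller dimensions, and they do not determine the dependence on $L/\mu$ for saddle point problems.

\appendix

\section{The Proof of Theorem~\ref{thm:upper}}\label{app:upper}

\paragraph{Polynomials.}
We have $j\ge2$ and $p(\lambda)=\prod_{i=1}^{j-1}(1-\lambda/\lambda_i)$, where $\lambda_i=j^2\sin^2(i\pi/j)\ge4$ and $\sum_i\lambda_i^{-1}=(j^2-1)/(3j^2)\in[1/4,1/3]$. The product formula and \eqref{eq:fejer} give
\begin{align*}
1+|\lambda|/4&\le p(\lambda)\le\mathrm e^{|\lambda|/3}&&(\lambda\le0),\\
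\max\{0,1-\lambda/3\}&\le p(\lambda)\le(1+\lambda/4)^{-1}&&(0\le\lambda\le j^2).
\end{align*}
For the second line we use the product when $\lambda\le4$, and $0\le p\le1/\lambda$ otherwise. Since $\psi_2=(1+p)\psi_1$ and $\mathrm e^{2/3}<2$, it follows that
\begin{equation}\label{eq:poly}
0\le\psi_1\le\psi_2,\quad0\le p\le4\psi_2\quad\text{on }[-j^2,j^2];\qquad\psi_2\le1,\quad\lambda\psi_2\le1\quad\text{on }[-1,j^2].
\end{equation}

\paragraph{Finite differences.}
For $\|v\|\le1$, a gradient difference with step $\eta$ approximates $\nabla^2f(x)v$ within $\eta$, even if each gradient has an error of norm $\eta^2/4$. In Option II we refresh with $\eta=n^{-1/2}$ and symmetrize, so a fresh $B$ has error at most $1$. Each step has length at most $1$, because $\|S\|\le1$. In all options, $H=\nabla^2f(x_i)$ therefore satisfies $\|H-B\|\le K$. As $\|SBS\|\le K$, we get $\|SHS\|\le2K$.

An iteration needs at most $2j$ products. For each one, we take a difference only along the normalized component orthogonal to the earlier directions. We then overwrite the coordinates of the result along those directions by the values that symmetry dictates. The results are exact products with one symmetric matrix within $2\sqrt j\,\eta$ of $SHS$ in Frobenius norm. Write this matrix as $\tilde H=SH'S$. Since $\|S^{-1}\|^2\le L+2$, the choice $\eta=1/(20(L+2)\sqrt j)$ gives $\|H'-H\|\le0.1$ and $\|\tilde H\|\le3K\le j^2$. We also allow $\tilde g=Sg$ with $\|g-\nabla f(x_i)\|\le0.01$.

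\paragraph{Descent.}
Suppose $\|s_2\|\ge1$. For an eigenvalue $\lambda$ of $\tilde H$, put $t=\psi_2(\lambda)/\|s_2\|\ge0$. Then $-t+\lambda t^2/2\le-t^2/2$. This is immediate for $\lambda\le-1$, and otherwise follows from $t\le1$ and $\lambda t\le1$. Summing in an eigenbasis, the unit vector $s=s_2/\|s_2\|$ satisfies $\tilde g^\top s+\frac12s^\top\tilde Hs\le-\frac12$. Hence
\[
f(x_{i+1})-f(x_i)\le-\tfrac12+0.01+0.05+\tfrac16\le-\tfrac14,
\]
and there are at most $N'$ iterations.

\paragraph{Termination.}
Suppose $\|s_2\|<1$. By \eqref{eq:poly}, $\|s_1\|\le1$ and $\|Sr\|\le4$. Also $r=g+H'Ss_1$. The correction $s'=-(B^2+K^2I)^{-1}Br$ satisfies
\[
\|s'\|\le\frac4K\max_{t\ge0}\frac t{(1+t^2)^{3/4}}\le\frac4K,\qquad\|r+Bs'\|=\|S^4r\|\le4,\qquad\|(H-B)s'\|\le4.
\]
The whole step has length at most $5$. So the gradient at the output has norm at most $4+4+0.1+0.01+25/2<21$.

Each iteration uses $\OO(\sqrt K)$ gradients, and there are at most $\lceil N'/K\rceil$ refreshes. Substituting the three values of $K$ gives the stated counts.\qed

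\section{The Proofs for Section~\ref{sec:quad}}

\subsection{The Proof of Lemma~\ref{lem:good}}

We use two facts on standard Gaussian matrices. First, $\|M\|\le3\sqrt d$ except with probability $\mathrm e^{-d/2}$. Second, for $1\le i<d$, the least singular value of a $(d-i+1)\times d$ matrix is at least $i/(2\mathrm e\sqrt d)$ except with probability $2^{-i}$ \cite[Proposition A.3]{HMT}.

Let $\lambda_1\le\dots\le\lambda_d$ be the eigenvalues of $W$. Almost surely, exactly $k$ of them vanish. For $k<i<d$, let $M_i$ consist of the first $d-i+1$ rows of $M$. Since $M_i^\top M_i\preceq M^\top M$, we have $9d\lambda_i\ge\sigma_{\min}(M_i)^2$. Also $\lambda_d\ge\lambda_{d-1}$. Hence, except with probability $2^{-k}+\mathrm e^{-d/2}$,
\[
(i/(20d))^2\le\lambda_i\le1\qquad(k<i\le d).
\]
Fix such an $M$. By \eqref{eq:fejer} and comparison with an integral,
\[
\sum_{i>k}p_{m/1000}(\lambda_i)^2\le\sum_{i\ge1}\min\Big\{1,\Big(\frac{20000k}i\Big)^4\Big\}\le27000k,\qquad
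\sum_{i>k}p_{400m}(\lambda_i)^2\le\sum_{i>k}\Big(\frac k{20i}\Big)^4\le\frac k{480000}.
\]
Suppose $X=\sum_ic_ig_i^2$ with independent standard Gaussians $g_i$, $0\le c_i\le1$ and $\sum_ic_i\le s$. Then $\E\,\mathrm e^{X/4}\le\mathrm e^{s/2}$, so $\Pr(X\ge4s)\le\mathrm e^{-s/2}$. We apply this to $k\|b_t-\bar v_t\|^2$ and $k\|v_t-\bar v_t\|^2$, with $s$ equal to the two bounds above. Moreover, $k\|\bar v_t\|^2$ is chi-squared with $k$ degrees of freedom. The claimed inequalities for one $t$ thus fail with probability at most $4\mathrm e^{-ck}$, for an absolute $c>0$. The total failure probability is at most $2^{-k}+\mathrm e^{-d/2}+4J\mathrm e^{-ck}$. Since $k=C_1J$, this is at most $0.1$ when $C_1$ is large.\qed

\subsection{The Proof of Lemma~\ref{lem:overlap}}

Let $V_i=\operatorname{span}(e_1,\dots,e_i)$ and $U_i=MV_i$. Let $\mathcal F_i$ be generated by the coins, by $Me_1,\dots,Me_i$, and by the restriction of $M^\top$ to $U_i$. These determine $We_1,\dots,We_i$.

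Conditionally on $\mathcal F_i$, the map $M'=P_{U_i^\perp}M|_{V_i^\perp}$ is a standard Gaussian matrix of size $(d-k-i)\times(d-i)$. This follows by induction. The next step reveals the column $M'e_{i+1}$, which is nonzero almost surely, and then the row of the remaining columns in the direction of that column. By rotational invariance, the block left over is standard Gaussian and independent of both.

If $Mw=0$, then $M'P_{V_i^\perp}w=0$, because $MP_{V_i}w\in U_i$. As $e_{i+1}\perp V_i$,
\[
\|Pe_{i+1}\|=\max_{w\in\ker M,\ \|w\|\le1}e_{i+1}^\top P_{V_i^\perp}w\le\|P_{\ker M'}e_{i+1}\|.
\]
Given $\mathcal F_i$, the vector $e_{i+1}$ is fixed and $\ker M'$ is a uniform $k$-dimensional subspace of $V_i^\perp$. The square of the right side therefore has conditional mean $k/(d-i)\le2/m$.\qed

\subsection{The Proof of Theorem~\ref{thm:puzzle}}

We play the game with unconditioned data, and let $\mathcal G$ be the event of Lemma~\ref{lem:good}. Let $\mathcal S_t$ be the event that round $t$ starts after at most $Jm/2000$ moves and lasts at most $m/1000$ moves. We claim that $\Pr(\mathcal S_t\cap\mathcal G)\le0.04$.

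Fix $t$. We define a simulator that accesses $W$ only through products, and whose coins are the player's coins and $\xi_1,\dots,\xi_J$.
\begin{enumerate}
\item In the first phase it runs the rounds $s<t$ exactly. At the start of each, it computes $b_s$ and $v_s$ with at most $400m$ products, and it withholds $v_s$ until the round ends. It halts if these rounds need more than $Jm/2000$ moves. This phase uses at most $401Jm\le d/1000$ products.
\item In the second phase it computes $b_t$ and runs the player for $m/1000$ moves, always reporting that the round has not ended. It never computes $v_t$. This phase uses at most $3m/1000$ products.
\end{enumerate}
By orthogonalizing and skipping dependent vectors, we may assume that the vectors multiplied are orthonormal. There are fewer than $d/2$ of them. Let $V$ and $V'\perp V$ be the spans of those used in the two phases. The phase of a product is known before it is made, so Lemma~\ref{lem:overlap} gives
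\[
\E\operatorname{tr}(PP_V)\le0.002k,\qquad\E\operatorname{tr}(PP_{V'})\le0.006.
\]
The vector $\xi_t$ is independent of $(M,V)$. Hence $\E\|P_V\bar v_t\|^2=\E\operatorname{tr}(PP_V)/k\le0.002$.

On $\mathcal S_t$, the simulated moves agree with the real ones up to and including the move that ends round $t$. So some $z\in V\oplus V'$ has $v_t^\top z>\|z\|/2$. On $\mathcal S_t\cap\mathcal G$, this implies
\[
0.49^2\le\|P_V\bar v_t\|^2+\|P_{V'}\bar v_t\|^2\le\|P_V\bar v_t\|^2+1.21\operatorname{tr}(PP_{V'}).
\]
The right side has mean at most $0.0093$, and Markov's inequality proves the claim.

If the player finishes within $Jm/2000$ moves, at least $J/2$ of the events $\mathcal S_t$ occur. By Markov's inequality, this happens together with $\mathcal G$ with probability at most $0.08$. Dividing by $\Pr(\mathcal G)\ge0.9$ completes the proof.\qed

\section{The Proofs for Section~\ref{sec:gen} and Theorem~\ref{thm:main}}

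We begin with three observations. First, induction on \eqref{eq:rec} gives $0\le G_\nu\le D_\ell$ at height $\ell$. Moreover,
\begin{equation}\label{eq:D}
2^{-\ell}D_\ell=D_0+\sum_{i=1}^\ell2^{-i}(16r_i+20)=\OO(1).
\end{equation}
Indeed, the extra terms of $r_i$ for $i>\tau_0$ contribute $\OO(K/J)$, and by \eqref{eq:cond} this is $\OO(1)$ whenever such $i$ exist.

Second, put $A_\nu=\alpha_\nu(D_{\ell-1}+16)+4\Lambda_{4r_\ell}(q_\nu)$ for $\nu$ of height $\ell\ge1$. Unrolling \eqref{eq:rec} gives
\begin{equation}\label{eq:unroll}
G_{\rm root}=\sum_{\nu\ \rm internal}\omega_\nu A_\nu+\sum_{t=1}^{2^\tau}\omega_t\big[G_t+\phi_t\gamma(q_{\nu(t)})\big],
\end{equation}
where the term with $\gamma$ is omitted for the last leaf.

Third, call $\nu$ \emph{active} at $x$ if $\omega_\nu(x)>0$. Since $(1-\alpha_\nu)\beta_\nu=0$, at most one node of each height is active. All derivatives of $\chi$ vanish wherever $\chi\in\{0,1\}$. So the weight of an inactive node vanishes at $x$ together with all its derivatives, and only active nodes contribute to the derivatives of $F$ at $x$.

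\subsection{The Proof of Lemma~\ref{lem:smooth}}

We have $F(0)\le\tau$ and $F\ge\tau-D_\tau$, so \eqref{eq:D} gives the first claim.

For $1\le j\le3$ and $\nu$ of height $\ell$, we have $\|\nabla^jq_\nu\|=\OO(\br{w_\ell}^{1-j})$. Wherever $\alpha_\nu$ or $\beta_\nu$ has a nonzero derivative, $\br{w_\ell}\ge q_\nu\ge r_\ell$. Their $j$th derivatives are therefore $\OO(r_\ell^{-j})$. A weight at height $\ell$ is a product of factors in $[0,1]$, one for each greater height. The Leibniz rule gives
\begin{equation}\label{eq:weights}
\|\nabla^j\omega_\nu\|=\OO\Big(\Big(\sum_{i>\ell}r_i^{-1}\Big)^j\Big)=\OO(2^{-3j\ell/4}),\qquad\|\nabla^j\omega_E\|=\OO(K^{-j})\quad\text{for epochs }E.
\end{equation}
We now bound the derivatives of order $j\in\{2,3\}$ of the terms in \eqref{eq:F} and \eqref{eq:unroll}.

\emph{Internal nodes.} By \eqref{eq:D} and $r_\ell\ge2^{3\ell/4}$, we have $A_\nu=\OO(2^\ell)$, $\|\nabla A_\nu\|=\OO(2^{\ell/4})$ and $\|\nabla^jA_\nu\|=\OO(1)$. With \eqref{eq:weights}, this gives
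\[
\nabla^j(\omega_\nu A_\nu)=\omega_\nu\nabla^jA_\nu+\OO(2^{-\ell/2}).
\]
The remainders are summable over the active nodes. The leading terms act on distinct blocks $w_\ell$, so the norm of their sum is at most the largest of their norms. The same block argument applies to $\sum_\ell\br{w_\ell}$. The total is $\OO(1)$.

\emph{Leaves.} At most one leaf is active. Its weight and its bracket in \eqref{eq:unroll} are $\OO(1)$, together with their first three derivatives.

\emph{Quadratic terms.} The map $z\mapsto\zeta(\|z\|)z/\|z\|$ and its first three derivatives are bounded by absolute constants. Since $\|W_E\|\le1$, scaling gives $\|\nabla^iQ_E\|=\OO(K^{3-i})$ for $0\le i\le3$. By \eqref{eq:weights}, $\|\nabla^j(\omega_EQ_E)\|=\OO(K^{3-j})$, and at most one epoch is active. Finally, $\|z\|^2/2$ has Hessian of norm $1$ and zero third derivative.

Adding these bounds gives $\|\nabla^2F\|=\OO(K)=\OO(m^2)$ and $\|\nabla^3F\|=\OO(1)$.\qed

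\subsection{The Proof of Lemma~\ref{lem:stat}}

Fix $x$ with $\|\nabla F(x)\|\le0.1$.

\paragraph{The block $z$.}
Let $E$ and $t$ be the active epoch and leaf, omitting their terms below if they do not exist. Then
\begin{equation}\label{eq:gradz}
\nabla_zF=z+\omega_E\nabla Q_E-\omega_t\big(\nabla G_t+\gamma(q_{\nu(t)})\nabla\phi_t\big),
\end{equation}
with $\|\nabla G_t\|\le400R$ and $\|\gamma\nabla\phi_t\|\le64$. The function $Q_E$ is nondecreasing along rays from the origin, so $z^\top\nabla Q_E\ge0$. Taking the inner product of \eqref{eq:gradz} with $z$ gives $\|z\|\le400R+65\le Z<K$. In particular, $\nabla Q_E=KW_Ez$. Also $|R\,b_t^\top z|\le a$, so $\nabla G_t=Rb_t$.

\paragraph{The blocks $w_\ell$.}
Let $\nu$ be active at height $\ell\ge1$. Regard all the $q$'s as independent variables, and let $\lambda$ be the partial derivative of $G_{\rm root}-\sum_E\omega_EQ_E$ with respect to $q_\nu$. By \eqref{eq:rec},
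\[
\frac{\partial G_\nu}{\partial q_\nu}=\alpha_\nu'\big(D_{\ell-1}+16-G_{\nu0}-\phi_{\nu0}\gamma\big)+\beta_\nu'G_{\nu1}+(1-\alpha_\nu)\phi_{\nu0}\gamma'+4\Lambda_{4r_\ell}',
\]
and all four terms are nonnegative. The function $G_{\rm root}$ depends on $q_\nu$ through $G_\nu$, with coefficient $\omega_\nu$. It also depends on it through the nondecreasing function $\phi_\nu$, with a nonnegative coefficient. The sum over epochs depends on $q_\nu$ only if $\ell>\tau_0$, and then its derivative is at most $(2/r_\ell)KZ^2/2\le0.01$ in absolute value. Hence
\begin{equation}\label{eq:lam}
\lambda\ge\omega_\nu\big[(1-\alpha_\nu)\phi_{\nu0}\gamma'(q_\nu)+4\Lambda'_{4r_\ell}(q_\nu)\big]-0.01\ge-0.01.
\end{equation}
With $\hat w=w_\ell/\br{w_\ell}$, we have $\nabla_{w_\ell}F=(1+\lambda/2)\hat w-\lambda u_\nu$. This has two consequences.
\begin{enumerate}
\item[(a)] $\lambda\le2.2$. Indeed, if $\lambda\ge0$, then $-0.1\le u_\nu^\top\nabla_{w_\ell}F\le1-\lambda/2$.
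\item[(b)] $q_\nu>-1$. Indeed, $\hat w$ is within $0.11/0.995<0.12$ of a nonnegative multiple of $u_\nu$. So $u_\nu^\top\hat w\ge\|\hat w\|-0.24$, which gives $q_\nu\ge\|w_\ell\|-0.74\br{w_\ell}\ge-0.74$.
\end{enumerate}

\paragraph{Induction.}
We show by induction on the height that $\omega_\nu=1$ implies $\phi_\nu=1$.

Let $t$ be a leaf with $\omega_t=1$. Its epoch has $\omega_E=1$, so \eqref{eq:gradz} gives $\|(I+KW_E)z-Rb_t\|\le65$. By Lemma~\ref{lem:good},
\[
\|(I+KW_E)^{-1}b_t-\bar v_t\|\le400\,(20m)^2/K\le0.01.
\]
Thus $\|z/R-\bar v_t\|\le0.02$. With $s=\|\bar v_t\|\ge0.9$, we obtain
\[
v_t^\top z-\br z/2\ge R\big(s^2-0.03s-0.0002-(s+0.02)/2\big)-1/2\ge1,
\]
so $\phi_t=1$.

Now let $\nu$ be internal with $\omega_\nu=1$. If $q_\nu\in[-1,1]$, then $\alpha_\nu=0$ and $\omega_{\nu0}=1$, so $\phi_{\nu0}=1$ by induction. Then \eqref{eq:lam} gives $\lambda\ge3.99$. If $q_\nu\in[1,4r_\ell]$, the ramp term gives $\lambda\ge3.99$ as well. Both cases contradict (a). By (b), we must have $q_\nu>4r_\ell$. Then $\beta_\nu=1$ and $\omega_{\nu1}=1$, so $\phi_\nu=\phi_{\nu1}=1$.

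Hence $\phi_{\rm root}=1$. Since $\phi_{\rm root}=\omega_t\phi_t$ for $t=2^\tau$, the lemma follows.\qed

\subsection{The Proof of Theorem~\ref{thm:lower}}

We count the output as one more cheap query, and compare the real run with an \emph{ideal run}.

\paragraph{The ideal run.}
It has stages $t=1,\dots,2^\tau$. A query at $x$ in stage $t$ \emph{passes} if $v_t^\top z>\|z\|/2$. It is answered from the function obtained from \eqref{eq:F} and \eqref{eq:unroll} by two changes:
\begin{itemize}
\item $\alpha_\nu$, $\beta_\nu$ and $A_\nu$ are replaced by $0$ for every $\nu=\nu(s)$ with $s\ge t$;
\item $\phi_t$ is replaced by $0$ if the query does not pass.
\end{itemize}
A passing query ends the stage. After the last stage, queries are answered from $F$.

The first change makes the weight of every leaf $t'>t$ zero. Indeed, the lowest common ancestor of $t$ and $t'$ is some $\nu(s)$ with $s\ge t$, and $t'$ lies in its right subtree. The weights of later epochs vanish for the same reason. So the reply depends only on the keys $u_{\nu(s)}$ and answers $v_s$ with $s<t$, the hints $b_1,\dots,b_t$, and the matrices of the current and earlier epochs. If the query passes, it also depends on $v_t$ and $u_{\nu(t)}$.

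\paragraph{Comparison with the real run.}
Call a query in stage $t$ \emph{lucky} if $q_{\nu(s)}(x)>0$ for some $s\ge t$. At a query that is not lucky, every replaced function vanishes with all its derivatives, so the ideal reply is the true one.

The queries made in stages $1,\dots,s$ of the ideal run are independent of $u_{\nu(s)}$. For fixed $w$ and a uniform unit vector $u\in\R^{n_0}$, the spherical cap bound gives $\Pr(u^\top w>\|w\|/2)\le\mathrm e^{-n_0/8}$. In both cases of the theorem $T+1\le m2^\tau$. So a lucky query occurs with probability at most $m4^\tau\mathrm e^{-n_0/8}\le0.1$.

Suppose that no query is lucky and that the output has $\|\nabla F\|\le0.1$. Then the two runs coincide. By Lemma~\ref{lem:stat}, the output either ends the last stage or comes after it. So all $2^\tau$ stages end within $T+1$ queries. A query ends at most one stage, which proves case~1.

\paragraph{Counting epochs.}
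Call an epoch \emph{fast} if the ideal run completes its $J$ stages with at most $Jm/2000$ queries, none of them a Hessian query. Fix an epoch $E$, and condition on the keys, the other puzzles and the algorithm's coins. The run before $E$ does not depend on the puzzle of $E$.

During $E$, consider a cheap query whose direction has $z$-component $\dot z$. It depends on $W_E$ only through $W_E\rho(z)$ and $W_E(D\rho(z)\dot z)$, and $\rho(z)$ is a known multiple of $z$. It can therefore be answered by the single move $(z,D\rho(z)\dot z)$. Until its first Hessian query in $E$, the ideal run is thus a player in the sense of Definition~\ref{def:game}. By Theorem~\ref{thm:puzzle}, $E$ is fast with probability at most $0.1$.

By Markov's inequality, with probability at least $0.8$ fewer than half of the $2^{\tau-\tau_0}$ epochs are fast. In case~2, at most a quarter of the epochs contain a Hessian query. Completing all stages then takes more than
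\[
\frac{2^{\tau-\tau_0}}4\cdot\frac{Jm}{2000}=\frac{m2^\tau}{8000}\ge T+1
\]
queries. The success probability is therefore at most $0.1+0.2$.\qed

\subsection{The Proof of Theorem~\ref{thm:main}}

The upper bound is Theorem~\ref{thm:upper}. For the lower bound, put $\sigma=\sqrt{10C_2\eps/L_2}$ and $f(x)=10\eps\sigma F(x/\sigma)$. Then $\|\nabla f(x)\|\le\eps$ if and only if $\|\nabla F(x/\sigma)\|\le0.1$. By Lemma~\ref{lem:smooth}, $f$ satisfies Assumptions~\ref{as:smooth} and~\ref{as:gap} provided that
\begin{equation}\label{eq:scale}
2^\tau\le c_1N\quad\text{and}\quad m^2\le\kappa/\sqrt{10C_2},\qquad\text{where }c_1=(10C_2)^{-3/2}\le1.
\end{equation}

Let $2^\tau$ be the largest power of two not exceeding $c_1N$. Let $c_2>0$ be a small absolute constant, and take $C$ large in terms of $c_2$. If $c_2m_*\ge1000$, let $m$ be the largest multiple of $1000$ not exceeding $c_2m_*$. Otherwise let $m=1000$. Let $J$ be the largest power of two not exceeding $\min\{m^2,2^\tau\}$. Then \eqref{eq:cond} and \eqref{eq:scale} hold.

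We check the dimension. We have $d=C_1mJ\le C_1\min\{m^3,mN\}$. Either $m=1000$, or $m\le2c_2n^{1/3}$, or $m\le2c_2n/N$. In each case $d\le n/2$. Also $\tau n_0=\OO(\log N\cdot\log(Nn))$, which is at most $n/2$ because $n\ge C\log^2N$. We extend $f$ to $\R^n$ by ignoring the remaining coordinates.

If $c_2m_*<1000$, then $m_*=\OO(1)$, and case~1 of Theorem~\ref{thm:lower} gives $T_h\ge2^\tau-1=\Omega(Nm_*)$.

Otherwise $m\ge c_2m_*/2$. If $h\ge1$, then $m\le2c_2\sqrt{N/h}$, so
\[
2^{\tau-\tau_0}\ge\frac{c_1N}{2m^2}\ge\frac{c_1h}{8c_2^2}\ge4h.
\]
The same inequality $2^{\tau-\tau_0}\ge4h$ is trivial for $h=0$. Case~2 gives $T_h+1>m2^\tau/8000$, so $T_h=\Omega(Nm_*)$.\qed

\section{The Proof of Corollary~\ref{cor:saddle}}

For the lower bound, take $f(x,y)=f_0(x)-\mu\|y\|^2/2$, where $f_0$ satisfies Assumptions~\ref{as:smooth} and~\ref{as:gap} on $\R^{n_x}$. A cheap query to $f$ is simulated by one to $f_0$, and $\|\nabla f_0(x)\|\le\|\nabla f(x,y)\|$. Theorem~\ref{thm:main} with $h=0$ gives $\Omega(T_*)$.

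For the upper bound, the maximizer $y^*(x)$ is $(L/\mu)$-Lipschitz. By the implicit function theorem,
\[
\nabla\Phi=\nabla_xf,\qquad\nabla^2\Phi=\nabla^2_{xx}f-\nabla^2_{xy}f\,(\nabla^2_{yy}f)^{-1}\nabla^2_{yx}f,
\]
with the right sides evaluated at $(x,y^*(x))$. So $\Phi$ satisfies Assumption~\ref{as:smooth} with constants depending only on $L$, $L_2$ and $\mu$.

Apply Algorithm~\ref{alg} to $\Phi$ with accuracy $\eps/2$, using Option II if $n_x\le\eps^{-3/4}$ and Option I otherwise. It needs $\OO(T_*)$ gradients of $\Phi$. By Appendix~\ref{app:upper}, it suffices to compute them with error $\eps^{\OO(1)}$, at points of norm $\eps^{-\OO(1)}$. Gradient ascent in $y$, started from $0$, achieves this in $\OO(\log(1/\eps))$ steps each. At the output $x$, we compute $y$ with $\|y-y^*(x)\|\le\eps/(2L)$ in the same way. Then $\|\nabla f(x,y)\|\le\|\nabla\Phi(x)\|+\eps/2\le\eps$.\qed

\end{document}
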